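\documentclass[11pt,letterpaper,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\HH}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\title[Infinite height growth for a vortex patch]{Infinite height growth for a vortex patch in the half-plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a bounded vortex patch for the 2D incompressible Euler
equation in the half-plane whose height above the wall tends to infinity
as $t\to\infty$, although its mean height is conserved. This settles, for
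disconnected patches, the half-plane version of the question whether
vorticity of one sign can spread without bound in a direction confined by
a conserved moment. The patch has countably many smooth components. They
carry out a sequence of point-vortex motions on successively slower time
scales, in which a fast vortex overtakes slow ones and releases the fluid
that they carry or lift.
\end{abstract}
\maketitle

\section{Introduction}

Let $\HH=\{x\in\mathbb R^2:x_2>0\}$. The vorticity of an ideal
incompressible fluid in $\HH$, with the slip condition on the wall,
satisfies
\begin{equation}\label{eq:euler}
 \partial_t\omega+u\cdot\nabla\omega=0,\qquad
 u(t,x)=\int_\HH K(x,y)\omega(t,y)\,dy,
\end{equation}
where
\[
 K=(\partial_{x_2}G,-\partial_{x_1}G),\qquad
 G(x,y)=\frac1{4\pi}\log\Bigl(1+\frac{4x_2y_2}{|x-y|^2}\Bigr).
\]
Equivalently, $\omega$ is a solution on $\mathbb R^2$ that is odd in
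$x_2$. We call $x_1$ the \emph{abscissa} and $x_2$ the \emph{height} of
$x$, and we write $B_r(z)$ for the open disk of radius $r$ about $z$.

Bounded, compactly supported data generate a unique global solution
\cite{Yudovich}. If $\omega_0=\mathbf1_{D_0}$, this solution is a vortex
patch $\mathbf1_{D_t}$, and smoothness of its boundary persists
\cite{Chemin,BC}.

For vorticity of one sign, a conserved moment prevents the bulk of the
vorticity from spreading. In the plane this moment is $\int|x|^2\omega$.
The support radius is then $O(t^{1/4})$ by a theorem of Cao, Fan and Wang
\cite{CFW}, which improves the bounds of \cite{Marchioro,ISG}. In the
half-plane the moment is $\int x_2\omega$, and the height of the support
is $O((t\log t)^{1/3})$ \cite{Iftimie,ILN}. In both settings the basic
question is whether the confined quantity can actually tend to infinity.
Fan, Guo and Luo \cite{FGL} recently showed that, for each $N$, some
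smooth simply connected patch in the unit disk of $\mathbb R^2$ reaches
diameter $N$. Their patch depends on $N$. To our knowledge, in neither
setting has a single nonnegative, bounded, compactly supported vorticity
been shown to spread without bound in the confined direction.

We give such a solution in the half-plane.

\begin{theorem}\label{thm:main}
There is an open set $D_0$, with closure in $\HH\cap B_1(0)$, such that
the solution $\omega(t)=\mathbf1_{D_t}$ of \eqref{eq:euler} satisfies
\[
 \lim_{t\to\infty}\ \sup_{x\in D_t}x_2=\infty .
\]
For every $t\ge0$, the set $D_t$ is a countable union of Jordan domains
with $C^\infty$ boundary, each at positive distance from the union of the
others.
\end{theorem}

The theorem does not settle the question in the whole plane. Our proof
uses the fact that a vortex near a wall travels away, so that its
influence on later stages decays. We also obtain no rate of growth, and
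we do not know whether a connected patch or a smooth vorticity can behave
in this way.

\subsection*{About the use of AI}
This manuscript was written by an AI model. No step of the proof relies
on numerical computation.

\subsection{Related work}
The closest earlier work is \cite{FGL}. We take from it the plan of
moving passive particles with point vortices, selecting subcurves at each
step, and afterwards giving the particles a small circulation. In
\cite{FGL} one bounded three-vortex motion drives the particle, and the
passage to a patch is made on a finite time interval. Here every group of
vortices is used once and must then be controlled forever.

The horizontal direction in $\HH$ is not confined by a conserved moment,
and linear growth of the support in that direction is known
\cite{ChoiJeong,ChenSun}. In the plane, growing supports have been
constructed with vorticity of both signs \cite{ISG,Zbarsky}.

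Small translating patches were constructed by contour dynamics in
\cite{HmidiMateu}, and the stability of ordered trains of Lamb dipoles is
proved in \cite{AJY}. We build our trains backward from $t=\infty$. This
method goes back to Merle \cite{Merle} and Martel \cite{Martel}, and was
applied to two Euler vortex pairs in \cite{DDMP}. On bounded intervals of
slow time we use the concentration theory of Marchioro and Pulvirenti
\cite{MP}, with higher moments as in the appendix of \cite{ISG}. The
permanent displacement of fluid by a passing body is the drift studied by
Darwin \cite{Darwin}.

\subsection{Outline of the construction}
The argument has five steps.

\medskip
\textbf{Step 1: One vortex.}
A point vortex travels parallel to the wall and carries a bounded region
of fluid, its \emph{atmosphere}. A particle outside the atmosphere rises
as the vortex passes, returns to its original height, and is left
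displaced horizontally. The displacement decreases strictly with the
height, so a passing vortex acts as a shear.

\medskip
\textbf{Step 2: Overtaking.}
Let a high, fast vortex overtake several low, slow ones. Its shear strips
fluid from their atmospheres and leaves it at the places of overtaking.
If a slow vortex is lifting a particle at that moment, the shear
separates the two, and the particle keeps part of the lift.

\medskip
\textbf{Step 3: Reproduction.}
Every vortex must be made of fluid from a fixed bounded set, and every
overtaking uses up one high particle of that fluid. However, one
overtaking serves any number of slow vortices. We can therefore spend $N$
high particles to produce $N$ particles that are higher by a factor
$3/2$, and repeat this forever.

\medskip
\textbf{Step 4: Adding a slow generation of patches.}
We realize each point-vortex motion by patches of area proportional to a
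small $\eta$. They begin to move at times of order $1/\eta$, when the
earlier patches are far away. We prescribe all shapes at $t=\infty$, so
that no component ever sheds a filament behind it.

\medskip
\textbf{Step 5: The limit.}
We add the generations one at a time and pass to the limit in the initial
data.

\section{The single-vortex motion}\label{sec:single}

\subsection{Notation and conventions}
We write $A\lesssim B$ or $A=O(B)$ if $|A|\le CB$, and $A\approx B$ if
$A\lesssim B\lesssim A$. Subscripts indicate additional dependence of the
constants. A \emph{curve} is a continuous image of a compact interval,
and $e_1=(1,0)$. If $x,y$ have bounded heights and $d=|x_1-y_1|\ge1$,
then
\begin{equation}\label{eq:far}
 |K|+|\nabla K|\lesssim d^{-2},\qquad
 |K_2|+|\nabla K_2|\lesssim d^{-3},\qquad
 |\nabla^nG|\lesssim d^{-n}\quad(2\le n\le4),
\end{equation}
where $\nabla$ acts on both variables.

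Point vortices $Z_j$ with circulations $\Gamma_j>0$ and a passive
particle $x$ move by
\begin{equation}\label{eq:pv}
 \dot Z_j=\frac{\Gamma_j}{4\pi Z_{j,2}}e_1+\sum_{i\ne j}\Gamma_iK(Z_j,Z_i),
 \qquad \dot x=\sum_i\Gamma_iK(x,Z_i).
\end{equation}
A solution on $[0,\infty)$ \emph{scatters} if
\begin{equation}\label{eq:scatter}
 Z_j(t)-\Bigl(\xi_j+\frac{\Gamma_jt}{4\pi y_j},\,y_j\Bigr)\longrightarrow0
\end{equation}
for some $\xi_j\in\mathbb R$ and $y_j>0$ with distinct ratios
$\Gamma_j/y_j$. By \eqref{eq:far}, this holds whenever the heights stay
in a compact subset of $(0,\infty)$ and the mutual distances eventually
grow linearly.

For a scattering solution, the velocity and its gradient are $O(t^{-2})$
on bounded sets. Hence, for each $y\in\HH$, there is a unique passive
trajectory $X(t,y)$ that tends to $y$ as $t\to\infty$. It depends
continuously on $y$. It is defined for all $t\ge0$, since the distance
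from a particle to a vortex or to the wall changes at a rate bounded by a
multiple of that distance. We say that $y$ \emph{comes from} $X(0,y)$.

\subsection{Atmosphere and drift}
An isolated vortex of circulation $\Gamma$ and height $b$ has speed
$v=\Gamma/(4\pi b)$. In the frame where it rests at $(0,b)$, particles
have velocity $v(-\partial_2\Psi_b,\partial_1\Psi_b)$, where
\[
 \Psi_b(x)=x_2-b\log\Bigl(1+\frac{4bx_2}{x_1^2+(x_2-b)^2}\Bigr)=b\Psi_1(x/b).
\]
We call $\Psi_{Z_2}(x_1-Z_1,x_2)$ the \emph{level} of a point $x$
relative to a vortex $Z$. The function $\Psi_b$ is even in $x_1$,
strictly increasing in $|x_1|$, and less than $x_2$. It is positive at
distance more than $2b$ from the vortex. On the axis,
\begin{equation}\label{eq:axis}
 \Psi_b(0,y)=y-2b\log\Bigl|\frac{y+b}{y-b}\Bigr|
\end{equation}
decreases from $0$ to $-\infty$ on $(0,b)$, increases to $\infty$ on
$(b,\infty)$, and is negative at $y=2b$. There are no critical points in
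$\HH$. Thus the negative level sets are closed streamlines around the
vortex; they form the atmosphere. The boundary of the atmosphere meets
the wall at the stagnation points $(\pm\sqrt3\,b,0)$.

A particle at level $c>0$ runs from $x_1=\infty$ to $x_1=-\infty$ in the
moving frame. Its height exceeds $c$ and tends to $c$ at both ends. Let
$d_b(c)=b\,d_1(c/b)$ be its total horizontal displacement in the fixed
frame.

\begin{lemma}[Drift]\label{lem:drift}
The function $d_b$ is strictly decreasing on $(0,\infty)$. For every
$M>0$ there is $Y$ such that
\begin{equation}\label{eq:slope}
 d_h(y)-d_h(y')\ge M(y'-y)\qquad(0<y<y'\le10,\quad h\ge Y).
\end{equation}
\end{lemma}
\begin{proof}
In complex notation $\Psi_1=\operatorname{Im}F$, where
\[
 F(z)=z-2i\log\frac{z+i}{z-i}=z+O(z^{-1}),\qquad F'(z)=1-\frac4{z^2+1}.
\]
The map $F$ is proper from $\{\Psi_1>0\}\subset\HH$ to $\HH$ and has
degree one. Let $z(\zeta)$ be its inverse. Along a streamline,
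$\zeta=p+ic$ satisfies $\dot p=-v|F'|^2$. The distance traveled by the
vortex, minus the distance by which the particle falls behind it, is
therefore
\[
 d_1(c)=\int_{\mathbb R}\bigl(|z'|^2-\operatorname{Re}z'\bigr)\,dp
 =\int_{\mathbb R}|z'(p+ic)-1|^2\,dp .
\]
Here we used $\int(z'-1)\,dp=0$. Since $z'-1=O(\zeta^{-2})$, the
Paley--Wiener theorem gives
$d_1(c)=\int_0^\infty e^{-2c\lambda}|g(\lambda)|^2\,d\lambda$ with
$g\ne0$. Thus $d_1$ is strictly decreasing and convex. As $F'$ has a
simple zero at $\sqrt3$, Fatou's lemma gives $d_1(0^+)=\infty$. The left
side of \eqref{eq:slope} is at least $|d_1'(10/h)|(y'-y)$, and
$|d_1'(10/h)|\to\infty$ as $h\to\infty$.
\end{proof}

\subsection{Integrable perturbations}
The next two lemmas hold on time intervals of any length.

\begin{lemma}[Passage]\label{lem:passage}
Suppose that
\[
 \dot Z=\frac{\Gamma}{4\pi Z_2}e_1+w_0(t),\qquad
 \dot x=\Gamma K(x,Z)+w_1(t),\qquad \int(|w_0|+|w_1|)\,dt\le\delta .
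\]
Let the initial height of $Z$ and the initial level of $x$ lie in a fixed
compact subset of $(0,\infty)$. If $\delta$ is small, then, as functions
of $s=\int\Gamma/(4\pi Z_2)\,dt$, both $Z$ and $x$ stay within $C\delta$
of the solution with $w_0=w_1=0$ and the same initial data.
\end{lemma}
\begin{proof}
This is clear for $Z$. The relative position $P=(x_1-Z_1,x_2)$ satisfies
$dP/ds=-e_1+U(P,Z_2)+e(s)$, where $U(P,b)=4\pi bK(P,(0,b))$ and
$\int|e|\,ds\le\delta$. Along the unperturbed solution,
$P_1(s)=P_1(0)-s+O(1)$. Near it, $U$ and its first derivatives are
$O((1+|P_1|)^{-2})$, which is integrable in $s$. Gr\"onwall's inequality
gives the claim.
\end{proof}

\begin{lemma}[Winding]\label{lem:winding}
There are absolute constants $\delta_0\le1/200$ and $\tau_0$ with the
following property. Let a vortex $Z$, of circulation $\Gamma$ and initial
height in $[1,4]$, and the surrounding fluid be subject to an additional
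smooth velocity $w$ with
\begin{equation}\label{eq:small}
 \int_0^t\sup_{\HH\cap B_9(Z)}|w|\,dt'\le\delta_0,\qquad \Gamma t\ge\tau_0 .
\end{equation}
Consider a material curve that initially starts at $Z$, lies weakly on
one side of the vertical line through $Z$, and reaches distance more than
$8$ from $Z$. At time $t$ it contains a subcurve in $B_9(Z(t))$ whose
heights cover $[b/4,2b]$, where $b=Z_2(t)$.
\end{lemma}
\begin{proof}
The period of the streamline $\Psi_1=c$ tends to infinity as $c\to0^-$.
Choose two levels with different periods such that
\[
 \max\{\Psi_1(0,1/4),\Psi_1(0,2)\}<c_1<c_2<0 .
\]
On closed streamlines let $\theta$ be the angle that increases uniformly
in time, with frequency $\varpi(\Psi_1)$, and vanishes directly above the
vortex. By symmetry, $\theta=\pi$ directly below it.

Use the normalized position $(x_1-Z_1,x_2)/Z_2$. The initial curve
contains a subcurve in $\{c_1\le\Psi_1\le c_2\}$ joining the two levels.
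On it $\theta$ varies by at most $\pi$, because the curve lies on one
side of the vortex. Its particles satisfy
\[
 \dot\Psi_1=O(\sup|w|),\qquad
 \dot\theta=\frac{\Gamma}{4\pi Z_2^2}\varpi(\Psi_1)+O(\sup|w|).
\]
If $\delta_0$ is small, their normalized levels stay close to
$[c_1,c_2]$, and the angles of the endpoints differ by at least
$c\Gamma t-C$. For large $\tau_0$ the subcurve makes a full turn. It then
meets the axis above height $2b$ and below height $b/4$.
\end{proof}

\section{Particle motion during one overtaking}\label{sec:overtake}

Consider vortices $Z_0,\dots,Z_k$ with abscissae $a_j(t)$. We call
$Z_1,\dots,Z_k$ the \emph{carriers}. Given $W,Y,\sigma,R>0$, we say that
the vortices form an \emph{overtaking system} if, at time $0$,
\begin{enumerate}[(O1)]
\item $Z_0$ has height $h\in[Y,4Y]$ and the carriers have heights in $[1,4]$;
\item $a_0<a_1<\dots<a_k$, and
 $\sum_{i\ge1,\,i\ne j}|a_i-a_j|^{-1}\le2/W$ for each $j\ge1$;
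\item $\Gamma_{j+1}\ge20\Gamma_j$ for $1\le j<k$, and $\Gamma_k\le\sigma\Gamma_0$;
\item $\Gamma_1(a_1-a_0)\ge R\,\Gamma_0$.
\end{enumerate}
Thus the carriers separate from one another, and each travels far before
$Z_0$ reaches it. Given $\rho>0$, let $s_j$ and $s_j'$ be the first times
at which $a_0-a_j$ equals $-\rho$ and $\rho$, respectively.

\subsection{The vortices}
\begin{lemma}\label{lem:vortices}
There is an absolute constant $W\ge100$ such that the following holds.
For $Y\ge100$, $k\ge1$ and $\eps>0$, there are $\rho\ge1/\eps$,
$\sigma>0$ and $R_0$ such that every overtaking system with $R\ge R_0$
scatters and has the properties below. The implicit constants depend only
on $Y$.
\begin{enumerate}[(i)]
\item All vortex heights stay in $[1/2,20Y]$. For $0\le t\le t'$,
\begin{gather}
 c\Gamma_j(t'-t)-C\le a_j(t')-a_j(t)\le C\Gamma_j(t'-t)+C
 \qquad(0\le j\le k),\label{eq:advance}\\
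 a_j(t)-a_i(t)\ge c\bigl(a_j(0)-a_i(0)+\Gamma_jt\bigr)
 \qquad(1\le i<j\le k).\label{eq:gap}
\end{gather}
Outside $[s_j,s_j']$, we have $\dot a_0-\dot a_j\approx\Gamma_0$, and the
height of $Z_j$ is within $1/100$ of its initial value.
\item We have $s_j'-s_j\lesssim\rho/\Gamma_0$ and
\begin{equation}\label{eq:travel}
 a_j(s_j)-a_j(0)\approx\Gamma_js_j\approx
 \frac{\Gamma_j}{\Gamma_0}\bigl(a_j(0)-a_0(0)\bigr).
\end{equation}
\item The velocity induced by the other vortices satisfies
\eqref{eq:small} for $Z=Z_j$ and $t=s_j$.
\item Let $x$ be either $Z_j$, or a particle that at time $s_j$ has
height at least $1/2$ and distance between $1/10$ and $4Y$ from $Z_j$.
Then
\[
 \bigl|x(s_j')-x(s_j)-d_h(x_2(s_j))\,e_1\bigr|\le\eps .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $\eps$ is small. We use a continuity argument. Assume
that the height of $Z_0$ stays within $1$ of $h$, and that the external
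velocity of each $Z_j$ has time integral at most $\delta_0$ outside
$[s_j,s_j']$. We show that these bounds improve if we choose first $\rho$
large, then $\sigma$ small, and then $R_0$ large.

\medskip\noindent\textbf{Step 1: The interval $[s_j,s_j']$.}
In the time variable $\Gamma_0t$, the velocities induced by the carriers
are $O(\sigma)$ away from their centers. At time $s_j$, the carrier $Z_j$
and the particles in (iv) have level at least $1/4$ relative to $Z_0$.
For $\sigma=0$ they are passive particles of an isolated vortex, and the
passage takes time $O(\rho)$. During it, their distances to $Z_0$ are
bounded below, and so are the distances of the particles to $Z_j$. For
fixed $\rho$, the true motion converges uniformly to this one as
$\sigma\to0$. By \eqref{eq:far}, this partial passage differs from a
complete one by $O(1/\rho)$. Thus $Z_j$ moves by $O(1)$ during the
interval, and at its end the height has changed by at most $\eps$. The
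height of $Z_0$ changes by $O(\rho\sigma)$.

\medskip\noindent\textbf{Step 2: The vortex $Z_0$ at other times.}
Outside $[s_j,s_j']$ we have
$|\dot a_j|\lesssim(\sigma+\rho^{-2})\Gamma_0$, while
$\dot a_0\approx\Gamma_0$. Hence $\dot a_0-\dot a_j\approx\Gamma_0$. By
\eqref{eq:far}, the velocity induced by $Z_0$ on $B_9(Z_j)$ has time
integral $O(1/\rho)$ there. The velocity induced by $Z_j$ at $Z_0$ has
integral $O(\Gamma_j/\Gamma_0)$. So the total change in the height of
$Z_0$ is $O_k(\rho\sigma)$, and Step 1 gives (iv). We also obtain
\eqref{eq:advance} and (ii). In particular, $\Gamma_1s_1\gtrsim R$.

\medskip\noindent\textbf{Step 3: Interactions between carriers.}
When their heights lie in $[0.99,4.01]$, the self-induced speeds of
consecutive carriers differ by a factor at least $4$. For $t\le s_1$ this
gives \eqref{eq:gap} with an absolute constant. On $[0,s_1]$, the
velocity induced by $Z_i$ on $B_9(Z_j)$ therefore has integral at most
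$C_0/|a_i(0)-a_j(0)|$, with $C_0$ absolute. Fix $W\ge4C_0/\delta_0$. By
(O2), the sum over $i$ is at most $\delta_0/2$.

For $t\ge s_1$ we have $\Gamma_jt\gtrsim R$, so \eqref{eq:gap} survives
the bounded displacements of Step 1. The remaining interactions between
carriers have integral $O(k/R)$. The total external integral is thus at
most $\delta_0/2+O(1/\rho+k/R)<\delta_0$. This closes the argument and
proves (i) and (iii). All distances eventually grow linearly, so the
system scatters.
\end{proof}

\subsection{Passive particles}
\begin{lemma}[Successive passages]\label{lem:successive}
In the setting of Lemma~\ref{lem:vortices}, let $r$ be large in terms of
$k$ and $Y$. Suppose that, for $t\ge t_0$, the strip $|x_1-\xi|\le r$
contains at most one vortex at a time. Consider a particle that at time
$t_0$ has $|x_1-\xi|\le r/8$ and height at most $4Y$. Let $c$ be its
level relative to the vortex then in the strip, or its height if there is
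none, and assume $c\ge1/2$.

Up to errors $O_{k,Y}(1/r)$, the following hold. The particle stays above
height $c$ and converges to a point of height $c$. Its horizontal
displacement is the one that the vortex initially in the strip would
cause alone, plus $d_b(c)$ for each vortex that crosses the strip later,
where $b$ is the height at which that vortex crosses.
\end{lemma}
\begin{proof}
By \eqref{eq:advance}, $a_j$ spends time $O(1/\Gamma_j)$ in each unit
interval and never moves back by more than $C$. As long as the particle
stays in $|x_1-\xi|\le r/4$, the vortices outside $|x_1-\xi|\le r/2$
therefore induce on it a velocity with time integral $O(k/r)$. Between
its first entrance into $|x_1-\xi|\le r/2$ and its last exit, a vortex
remains in the larger strip, so its own external velocity also has
integral $O(k/r)$. Apply Lemma~\ref{lem:passage} to each of these at most
$k+1$ passages. The particle moves by $O_k(1)<r/8$ in total, which
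justifies the assumption on its position.
\end{proof}

\begin{proposition}[Effects of one overtaking]\label{prop:effects}
There are absolute constants $Y\ge100$ and $\kappa>0$, and for each $k$
there are $\rho_k,\sigma_k,R_k,C_k$, such that every overtaking system
with $\sigma=\sigma_k$ and $R\ge R_k$ satisfies Lemma~\ref{lem:vortices}
with $\rho=\rho_k$, as well as the following.
\begin{enumerate}[(a)]
\item Let a particle start with height $y\in[1,4Y]$ and with abscissa at
distance at least $R$ from all $a_j(0)$, $j\ge0$, and all $a_j(s_j)$,
$j\ge1$. Then it stays above height $y-C_k/R$ and converges. Its height
changes by at most $C_k/R$ and its abscissa by at most $C_k$.
\item Suppose that a curve is initially placed relative to a carrier
$Z_j$ as in Lemma~\ref{lem:winding}. Then there is a curve coming from it
that lies in
\[
 \{|x_1-a_j(s_j)|\le C_k,\quad 1.6\le x_2\le2.6\}
\]
and whose endpoints have horizontal distance at least $2W$.
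\item Suppose that the carriers start at least $R$ apart. Let a particle
$q$ start with height $y\in[1,2Y]$ and abscissa $a_j(0)+\ell$, where
$1\le j<k$ and $R\le\ell\le a_{j+1}(0)-a_j(0)-R$. Put
$\Phi=q_1(s_j)-a_j(s_j)$. Then
\[
 \Phi>0\ \text{ if }\ a_j(s_j)-a_j(0)\le\ell/2,\qquad
 \Phi<0\ \text{ if }\ a_j(s_j)-a_j(0)\ge2\ell .
\]
If $\Phi=0$, then $q$ converges to a point with height in
$[y+\kappa,y+10]$, and its abscissa changes by at most $C_k$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $M$ be a large absolute constant, chosen in Step 2, and take $Y$ from
\eqref{eq:slope}. Define
\[
 2\kappa=\min\{\Psi_b(1,y)-\Psi_b(0,y):\ 1/2\le b\le5,\ 2b\le y\le3Y\}>0 .
\]
Apply Lemma~\ref{lem:vortices} with $\eps$ small in terms of $k$, and
take $R_k\gg\rho$. By \eqref{eq:gap}, Lemma~\ref{lem:successive} applies
with
\begin{equation}\label{eq:after}
 t_0=s_j',\qquad \xi=a_j(s_j'),\qquad r=\rho/2,
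\end{equation}
and its errors are then $O_k(\eps)$.

\medskip\noindent\textbf{Step 1: Proof of (a).}
Consider the strip of half-width $r=c_1R$ about the particle, where
$c_1>0$ is small. If a carrier $Z_j$ is in it at time $t$, then
$\Gamma_jt\gtrsim R$ by \eqref{eq:advance}. By \eqref{eq:gap}, no other
carrier is in the strip. If $Z_0$ were in it as well, then
$|t-s_j|\lesssim(r+\rho)/\Gamma_0$. The particle would then start within
$C(r+\rho)<R$ of $a_j(s_j)$, a contradiction. So
Lemma~\ref{lem:successive} applies with $t_0=0$.

\medskip\noindent\textbf{Step 2: Proof of (b).}
Let $b\in[0.99,4.01]$ be the height of $Z_j$ at time $s_j$. Put
$I=[2.4,2.5]$ if $1.5<b<2$, and $I=[1.7,1.8]$ otherwise. Then
$I\subset[b/4,2b]$ and $\operatorname{dist}(b,I)\ge1/5$. By
Lemma~\ref{lem:winding}, at time $s_j$ there is a subcurve in $B_9(Z_j)$
with heights in $I$ that joins the two extreme heights.

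At time $s_j'$, by Lemma~\ref{lem:vortices}(iv) and \eqref{eq:slope}, its
points have horizontal distance between $M/5-10$ and $C$ from $Z_j$. Its
lower endpoint is ahead of the upper one by at least $M/10-19$. For large
$M$, the levels of its points differ from their heights by less than
$1/100$. Now use \eqref{eq:after}. The remaining displacement caused by
$Z_j$ is at most a constant $C_0$ independent of $M$ and $Y$. By
Lemma~\ref{lem:drift}, each later passage moves the lower endpoint
farther than the upper one. The final horizontal distance between the
endpoints is therefore at least $M/10-20-2C_0$, which exceeds $2W$ for
large $M$. The particles converge uniformly, so their limits form a
curve.

\medskip\noindent\textbf{Step 3: Proof of (c).}
Let $t_*$ be the first time at which $q_1-a_j=-\rho/2$, or $s_j$ if that
is earlier. Until $t_*$, and while $q$ stays within a bounded distance of
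its starting point, all vortices except $Z_j$ are at least $\rho/2$ away
from both $q$ and $Z_j$. Their contributions have time integral
$O_k(1/\rho)$. Lemma~\ref{lem:passage} shows that on $[0,t_*]$ the
particle indeed moves by $O(1)$, and that its level is $y+O_k(\eps)$.

If $t_*=s_j$, then $\Phi=\ell-(a_j(s_j)-a_j(0))+O(1)$. If $t_*<s_j$, then
$a_j(s_j)-a_j(0)>\ell/2$ and $\Phi<0$. Indeed, while $q_1-a_j$ lies in
$[-\rho/2,-\rho/4]$ and $t\le s_j$, it decreases up to an error with time
integral $O_k(1/\rho)$, so it cannot cross this interval again. This
proves the sign conditions.

If $\Phi=0$, then at time $s_j$ the particle is on the vertical line
through $Z_j$ and has positive level. By \eqref{eq:axis}, its height
$y_*$ satisfies
\[
 \Psi_b(0,y_*)=y+O_k(\eps),\qquad 2b<y_*\le y+9 .
\]
At time $s_j'$ its horizontal distance from $Z_j$ is at least
$d_h(b)-d_h(2b)-2\eps\ge1$. By \eqref{eq:after}, its limiting height lies
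in $[\Psi_b(1,y_*),y_*]$ up to $O_k(\eps)$. The definition of $\kappa$
completes the proof.
\end{proof}

\section{Iteration and infinite growth}\label{sec:iteration}

\begin{proposition}\label{prop:sequence}
There are compact sets $E_0,E_1,\dots\subset\HH$, scattering solutions
$\cS_1,\cS_2,\dots$ of \eqref{eq:pv} with passive trajectories
$X_n(t,y)$, points $p_n\in E_n$, and numbers $h_n\to\infty$ such that
\begin{enumerate}[(i)]
\item the vortices of $\cS_n$ start in $E_{n-1}$, and $X_n(0,E_n)\subset E_{n-1}$;
\item $X_n(t,p_n)$ has height at least $h_n$ for all $t\ge0$;
\item for some $m>n$, the map $X_{n+1}(0,\cdot)\circ\dots\circ X_{m-1}(0,\cdot)$
sends the initial position of a vortex of $\cS_m$ to $p_n$.
\end{enumerate}
\end{proposition}
\begin{proof}
A \emph{seed} is a curve in a rectangle $[a,a+W]\times[1,4]$ whose
endpoints lie on the two vertical sides. If a carrier starts at an
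endpoint of a seed, Proposition~\ref{prop:effects}(b) applies. The
resulting curve contains a seed, and also the dilate of a seed by $3/2$.
A \emph{reserve} is a set of $N$ points with heights in $[5Y/4,3Y]$ and
with abscissae at least $2R$ apart.

Start with a reserve and a seed at distance at least $L$ to its right. In
each \emph{round} we run an overtaking system. The vortex $Z_0$ starts at
the rightmost unused point of the reserve and has $\Gamma_0=1$. We then
replace the points and curves that we keep by their limits. We show that
$N$ rounds produce the dilate by $3/2$ of a configuration of the initial
type.

The rounds form three groups, with $N=n_1+n_2+n_3$. Put
$n_2=\lceil2Y/\kappa\rceil$. The number $n_3$ and a large constant $Q$
below are absolute. Choose $n_1$ so that
\begin{equation}\label{eq:count}
 k_*:=2^{n_1}>N(n_2+1).
\end{equation}
Next choose $R\ge k_*W$ such that $R\ge R_k$ and $R\ge4NC_k$ for all
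$k\le k_*$. Finally take $L$ large. In $N$ rounds,
Proposition~\ref{prop:effects}(a) changes the height of a point by at
most $1/4$, and parts (a) and (c) change its abscissa by at most $R/4$.
In particular, part (a) applies to the unused reserve in every round.
These points keep their heights in $[Y,4Y]$ and stay $R$ apart, and
$L':=a_1(0)-a_0(0)$ will always be at least $L/2$.

\medskip\noindent\textbf{Step 1: Doubling the seeds, $n_1$ rounds.}
Suppose that we have $k/2$ seeds, at least $R$ apart, in a horizontal
interval of length at most $S$. Here $S\ge R$ is independent of $L$;
initially $S=R$. Place carriers at all $k$ endpoints, with
$\Gamma_j=Q^jS/L'$. Conditions (O1)--(O4) hold for large $L$. By
\eqref{eq:travel}, the $j$th carrier travels a distance comparable to
$Q^jS$ before it is overtaken. We obtain $k$ new seeds. If $Q$ is large,
\begin{equation}\label{eq:lacunary}
 \text{the $i$th and $j$th new seeds, $i<j$, have distance}\approx Q^jS,
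\end{equation}
with constants independent of $Q$, and this distance exceeds $4R$. After
$n_1$ rounds we have $k_*$ seeds satisfying \eqref{eq:lacunary}.

\medskip\noindent\textbf{Step 2: Lifting, $n_2$ rounds.}
By \eqref{eq:count}, we can keep the last seed together with one point
from each of the first $N(n_2+1)$ seeds. These points have heights in
$[1.6,2.6]$. Divide them into $N$ consecutive blocks of $n_2+1$ points.
We lift the rightmost point of each block, using the others as carriers.
A block is \emph{finished} once its rightmost point has ended a round at
height at least $2Y$.

In each round, take one unused carrier from every unfinished block. Let
$\ell_j$ be the horizontal distance from the $j$th carrier to the
rightmost point of its block. Let its circulation vary in
\[
 \frac{\ell_j}{C_*L'}\le\Gamma_j\le\frac{C_*\ell_j}{L'} .
\]
By \eqref{eq:travel}, we can choose the absolute constant $C_*$ so that
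the distance traveled is at most $\ell_j/2$ at the lower end and at least
$2\ell_j$ at the upper end. Place a last carrier at an endpoint of the
seed, with circulation $Q^{k_*}S/L'$, where $S$ is the value in the last
round of Step 1. By \eqref{eq:lacunary}, conditions (O1)--(O4) hold on
the whole box of parameters if $Q$ and $L$ are large.

The quantities $\Phi_j$ of Proposition~\ref{prop:effects}(c) are
continuous on this box, since $a_0-a_j$ crosses $-\rho$ transversally.
Each $\Phi_j$ has opposite signs on the two corresponding faces. By the
Poincar\'e--Miranda theorem they have a common zero. With these
circulations, the rightmost point of every unfinished block gains height
at least $\kappa$. Part (a) applies to all other points that we keep, and
part (b) renews the seed farther to the right.

After $n_2$ rounds all blocks are finished. We keep their $N$ rightmost
points and the seed.

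\medskip\noindent\textbf{Step 3: Moving the seed, $n_3$ rounds.}
Use a single carrier, at an endpoint of the seed, with
$\Gamma_1=\sigma_1$. By \eqref{eq:travel}, each round moves the seed to
the right by at least $c\sigma_1L$. An absolute number $n_3$ of rounds
moves it by at least $2L$. Part (a) applies to the $N$ lifted points. At
the end they have heights in $[2Y-1,2Y+11]$, they are at least $3R$
apart, and the last curve produced by (b) lies at least $3L/2$ to their
right. This is the required dilated configuration.

\medskip\noindent\textbf{Step 4: Repetition.}
The system \eqref{eq:pv} is invariant under dilations, up to a change of
the time unit, so we can repeat the cycle forever. Let $\cS_n$ be the
$n$th round, and let $E_n$ consist of the points and curves kept after
it. Then (i) holds. Let $p_n$ be a still unused point of the reserve or,
in the last round of a cycle, a point of the new reserve.
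Proposition~\ref{prop:effects}(a) gives (ii) with
$h_n=(3/2)^{\lfloor(n-1)/N\rfloor}Y$. Every point of a reserve is
eventually used as $Z_0$, which gives (iii).
\end{proof}

\section{From point vortices to patches}\label{sec:patches}

All patches have vorticity $1$, so the circulation of a component is its
area. We use two classical facts, applied to the odd extension.

\emph{Stability} \cite{Yudovich,MB}. On a bounded time interval, the
flows of patches of bounded area and their inverses have a common modulus
of continuity. If patches in a fixed bounded set converge in $L^1$ at one
time, their flows converge locally uniformly.

\emph{Persistence of regularity} \cite{Chemin,BC}. A smooth component
that keeps a positive distance from the wall and from the rest of the
patch remains smooth. The bounds depend only on this distance, the total
area, the initial curve and the elapsed time. Here the rest of the patch
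and the images only add a velocity that is smooth near the component,
which does not affect those estimates.

\subsection{Nearly circular components}
Consider a smooth component with area $\gamma=\pi\eps^2$ and centroid
$z(t)$. When it is close to a disk, we write its boundary as
$z+\eps\sqrt{1+2\varphi(\theta)}\,e^{i\theta}$ and call $\varphi$ its
\emph{shape}. Let $\psi_{\rm o}$ be the integral of $G(\cdot,y)$ over the
other components. The shape is driven by $P=(\mu,V)$, where
\[
 \mu=\eps/z_2,\qquad
 V(X)=\eps^{-2}\bigl(\psi_{\rm o}(z+\eps X)-\psi_{\rm o}(z)
 -\eps\nabla\psi_{\rm o}(z)\cdot X\bigr).
\]
If $B_{3\eps}(z)\subset\HH$ meets no other component, $V$ is harmonic in
$B_3(0)$. Let $\|V\|$ be its supremum norm there, and put
\[
 |P|=\mu^2+\|V\|,\qquad |\dot P|=|\partial_t\mu^2|+\|\partial_tV\|.
\]
The next two lemmas are proved in the appendices.

\begin{lemma}[Shape estimate]\label{lem:shape}
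There are $\delta_1>0$ and smooth shapes $\varphi_*(P)$, defined for
$|P|\le\delta_1$, such that $\varphi_*(0)=0$ and, for every $s$,
\[
 \|\varphi_*(P)-\varphi_*(\widetilde P)\|_{H^s}
 \lesssim_s|\mu^2-\widetilde\mu^2|+\|V-\widetilde V\| .
\]
An isolated component of shape $\varphi_*(\mu,0)$ translates uniformly.
Suppose that on $[t_0,t_1]$ no other component meets $B_{3\eps}(z)$ and
$|P|\le\delta_1$. Put
\[
 m_s(t)=\|\varphi(t_1)-\varphi_*(P(t_1))\|_{H^s}+\int_t^{t_1}|\dot P|\,dt' .
\]
If $m_3(t_0)+\int_{t_0}^{t_1}m_3\,dt\le\delta_1$, then the shape is
defined on $[t_0,t_1]$, and
\[
 \|\varphi(t)-\varphi_*(P(t))\|_{H^s}\lesssim_sm_s(t)
 \qquad\text{for every integer }s\ge3 .
\]
\end{lemma}

\begin{lemma}[Concentration]\label{lem:concentration}
Let a patch of area $\gamma=\pi\eps^2$ in $\mathbb R^2$ move with its own
velocity plus a divergence-free field that has Lipschitz constant
$\Lambda(t)$ on the patch. Suppose that the time interval has length at
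most $C_0/\gamma$, that $\int\Lambda\,dt\le C_0$, and that the diameter
is at most $4\eps$ at one end of the interval. For small $\eps$, the
diameter is $O_{C_0}(\eps^{1/8})$ throughout.
\end{lemma}

\subsection{Trains of patches}
An \emph{asymptotic datum} is a finite list
$\cA=\{(\gamma_j,\xi_j,y_j)\}$ with
$\mu_j^2:=\gamma_j/(\pi y_j^2)\le\delta_1/8$, such that the corresponding
translating patches have distinct speeds
\[
 v_j=\frac{\gamma_j}{4\pi y_j}\bigl(1+O(\mu_j)\bigr).
\]
Let $\cC(\cA)$ be the set of patch solutions with the following
properties. There is one smooth Jordan component of area $\gamma_j$ for
each $j$, and the closures are disjoint and lie in $\HH$. For some
constants $C,C_s$, all $s$ and all large $t$,
\begin{equation}\label{eq:train}
\begin{gathered}
 |z_{j,1}-\xi_j-v_jt|\le\frac C{\gamma_jt},\qquad
 |z_{j,2}-y_j|\le\frac C{(\gamma_jt)^2},\\
 \|\varphi_j-\varphi_*(\mu_j,0)\|_{H^s}\le\frac{C_s}{\gamma_jt^2}.
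\end{gathered}
\end{equation}
We will not need uniqueness in this class. For $\omega\in\cC(\cA)$, let
$X^\omega(t,y)$ be the fluid trajectory that tends to $y$. It is defined
as in Section~\ref{sec:single}.

Fix $\cA$, possibly empty, and a scattering solution $Z_j(t)$ with
asymptotics \eqref{eq:scatter} and passive trajectories $X(t,y)$. For
small $\eta>0$, let $\cA_\eta$ be obtained by adding the triples
$(\eta\Gamma_j,\xi_j,y_j)$ to $\cA$. We speak of \emph{old} and
\emph{new} components. In the rest of this section, constants may depend
on $\cA$ and on the scattering solution, but not on $\eta$.

\begin{lemma}\label{lem:train}
There is $T_0$ such that the following hold for small $\eta$.
\begin{enumerate}[(i)]
\item The set $\cC(\cA_\eta)$ is nonempty. All its members satisfy
\eqref{eq:train} for $t\ge T_0/\eta$, with common constants.
\item Let $B\subset\HH$ be compact and let $t_0$ be large in terms of
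$B$. If the new components of a member stay in $B$ on $[t_0,T_0/\eta]$,
then its old components satisfy \eqref{eq:train} for $t\ge t_0$, with
constants that may depend also on $B$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $t_1$ large. Place the centroids at $(\xi_j+v_jt_1,y_j)$, give the
components the shapes $\varphi_*(\mu_j,0)$, and solve \eqref{eq:euler}
backward. Assume, on an interval $[t,t_1]$ with $t\ge T_0/\eta$, that
each centroid is within $y_j/2$ of its asymptotic position and that each
component lies in $B_{2\eps_j}(z_j)$. For large $T_0$, the distance
between components $i$ and $j$ is then
$d_{ij}\gtrsim(\gamma_i+\gamma_j)t$.

By the symmetries of $G$, a component and its own image give its centroid
a purely horizontal velocity. This velocity is $\gamma_j/z_{j,2}$ times a
smooth function of $\varphi_j$ and $\eps_j/z_{j,2}$. By \eqref{eq:far},
the other components add $O(1/(\gamma_jt^2))$ to it, and
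\begin{equation}\label{eq:forcing}
 |\dot z_j|\lesssim\gamma_j,\qquad
 |\dot z_{j,2}|\lesssim\sum_{i\ne j}\frac{\gamma_i}{d_{ij}^3}\lesssim\frac1{\gamma_j^2t^3},\qquad
 \|V_j\|\lesssim\sum_{i\ne j}\frac{\gamma_i}{d_{ij}^2}\lesssim\frac1{\gamma_jt^2}.
\end{equation}
On the $i$th component $D^i$ we have $|u|\lesssim\eps_i$. For $x$ near
$z_j$, expanding the kernel at $z_i$ gives
\[
 \partial_t\int_{D^i}\nabla_x^2G(x,y)\,dy
 =\gamma_i\dot z_i\cdot\nabla_y\nabla_x^2G(x,z_i)+O(\gamma_i\eps_i^2d_{ij}^{-4})
 =O(\gamma_i^2d_{ij}^{-3}).
\]
Taking the motion of $z_j$ into account, we obtain
\begin{equation}\label{eq:variation}
 |\dot P_j|\lesssim\gamma_j|\dot z_{j,2}|
 +\sum_{i\ne j}\frac{\gamma_i(\gamma_i+\gamma_j)}{d_{ij}^3}
 \lesssim\frac1{\gamma_jt^3}.
\end{equation}
Thus $m_s(t)\lesssim_s1/(\gamma_jt^2)$ and
$\int m_3\,dt\lesssim1/(\gamma_jt)\lesssim1/T_0$. Integration of
\eqref{eq:forcing} gives the second bound in \eqref{eq:train}.
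Lemma~\ref{lem:shape} then gives the third. These two imply
$|\dot z_{j,1}-v_j|\lesssim1/(\gamma_jt^2)$, which gives the first. For
large $T_0$ our assumptions are improved, so the bounds hold on
$[T_0/\eta,t_1]$. A subsequential limit as $t_1\to\infty$ belongs to
$\cC(\cA_\eta)$.

For an arbitrary member of $\cC(\cA_\eta)$, the assumptions hold for all
large times. The same argument applies, with $t_1\to\infty$. The shape
error at $t_1$ is $O(t_1^{-2})$, so it contributes nothing to $m_s$ or to
$\int m_3\,dt$ in the limit. This proves (i).

In (ii), the new components are at distance $\gtrsim t$ from the old
ones, and $\|u\|_{L^\infty}\lesssim1$. Whatever their shapes,
\eqref{eq:forcing} and the last bound in \eqref{eq:variation} therefore
remain true for each old index $j$. The argument continues down to $t_0$.
\end{proof}

\subsection{Adding a slow generation}
\begin{proposition}\label{prop:add}
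Let $\eta\to0$ along a sequence and let $\omega^\eta\in\cC(\cA_\eta)$.
Along a subsequence, there is $\omega\in\cC(\cA)$ such that
\begin{enumerate}[(i)]
\item the boundaries of the old components converge in $C^\infty$ to
those of $\omega$, locally uniformly in $t\ge0$;
\item the $j$th new component shrinks to the point $X^\omega(t,Z_j(0))$,
locally uniformly in $t\ge0$;
\item locally uniformly in $y\in\HH$,
\[
 \sup_{t\ge0}\bigl|X^{\omega^\eta}(t,y)-X^\omega\bigl(t,X(\eta t,y)\bigr)\bigr|\longrightarrow0 .
\]
\end{enumerate}
\end{proposition}
\begin{proof}
\noindent\textbf{Step 1: Times $t\ge T_0/\eta$.}
By \eqref{eq:train}, the rescaled new centroids $z_j(\tau/\eta)$ converge
along a subsequence, locally uniformly for $\tau\ge T_0$. The limit
solves \eqref{eq:pv} and has the asymptotics \eqref{eq:scatter}. Let
$\Delta(\tau)$ be the supremum on $[\tau,\infty)$ of its distance from
$(Z_j)$. Integrating from infinity and using \eqref{eq:far}, we bound the
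difference of the heights by $C\tau^{-2}\Delta(\tau)$, and then that of
the abscissae by $C\tau^{-1}\Delta(\tau)$. Hence $\Delta=0$ for large
$\tau$, and the limit is $(Z_j)$.

\medskip\noindent\textbf{Step 2: Times $T\le t\le T_0/\eta$.}
Choose $r>0$ much smaller than the distances of the $Z_j(\tau)$ from one
another and from the wall for $0\le\tau\le T_0$. Go backward from
$T_0/\eta$ as long as $t\ge T$ and each new component lies in
$B_r(Z_j(\eta t))$. If $T$ is large, Lemma~\ref{lem:train}(ii) applies.
The old components then induce on these disks a velocity that is
$O(t^{-2})$ in $C^1$.

Apart from its own planar velocity, each new component is therefore
subject to a field with Lipschitz constant $O(\eta+t^{-2})$.
Lemma~\ref{lem:concentration} shows that its diameter is $o(1)$. The
centroids satisfy \eqref{eq:pv}, with circulations $\eta\Gamma_j$, up to
an error $o(\eta)+O(t^{-2})$. By Gr\"onwall's inequality and Step 1,
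\begin{equation}\label{eq:follow}
 |z_j(t)-Z_j(\eta t)|\le C/t+o(1).
\end{equation}
For $T$ large and $\eta$ small, the argument therefore reaches $t=T$.

\medskip\noindent\textbf{Step 3: Bounded times.}
At time $T$ the old components are precompact in $C^\infty$, and they are
uniformly separated from one another and from the new ones. The new area
tends to zero. By stability, a subsequence of the flows converges to the
flow of a patch $\omega$. This patch satisfies \eqref{eq:train} for
$t\ge T$. Persistence of regularity gives $\omega\in\cC(\cA)$ and (i).
The $j$th new component shrinks to a trajectory of $\omega$. By
\eqref{eq:follow}, this trajectory tends to $Z_j(0)$, which proves (ii).

\medskip\noindent\textbf{Step 4: Passive particles.}
Let $y$ range over a compact set. For large $\eta t$, both
$X^{\omega^\eta}(t,y)$ and $X(\eta t,y)$ are within $C/(\eta t)$ of $y$.
The paths $X(\tau,y)$ keep a positive distance from the vortices, and the
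velocity gradient near them is integrable over $\tau\ge0$. Apply
Gr\"onwall's inequality backward from $t=\tau_1/\eta$, let $\eta\to0$,
and then let $\tau_1\to\infty$. After increasing $T$, we obtain,
uniformly for $t\ge T$,
\[
 |X^{\omega^\eta}(t,y)-X(\eta t,y)|\le C/t+o(1).
\]
As in Step 3, it follows that
$X^{\omega^\eta}(t,y)\to X^\omega(t,X(0,y))$ on bounded time intervals.
Since $X^\omega(t,y')-y'=O(1/t)$ for $y'$ in compact sets, these two
statements give (iii).
\end{proof}

\section{Proof of the main theorem}\label{sec:main}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $E_n,\cS_n,X_n,p_n,h_n$ from Proposition~\ref{prop:sequence}. We
construct asymptotic data $\cA_n$ and write $\cC_n=\cC(\cA_n)$. Let
$\cA_0$ be empty, so that $\cC_0=\{0\}$ and $X^0(t,y)=y$.

Suppose that $\cA_{n-1}$ has been chosen. The bounds \eqref{eq:train} are
uniform on $\cC_{n-1}$. We can therefore choose $t_{n-1}\ge n$, larger
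than the previously chosen times, such that
\[
 |X^\omega(t,y)-y|\le1\qquad\text{for }\omega\in\cC_{n-1},\quad t\ge t_{n-1},\quad
 y\in X_n([0,\infty),p_n).
\]
By the same bounds, stability and persistence of regularity, the initial
boundaries of the members of $\cC_{n-1}$ lie in a $C^\infty$-compact
family of regular Jordan curves. Moreover, the initial components of
$\omega\in\cC_{n-1}$, the set $X^\omega(0,E_{n-1})$ and the wall are
uniformly separated, because their images at a large time are. Choose
$0<\alpha_n\le\alpha_{n-1}/2$, where $\alpha_0=1$, so that these
separations exceed $10\alpha_n$. We also require that every curve
$2\alpha_n$-close in $C^1$ to one of these boundaries be a regular Jordan
curve. Curves are compared in constant-speed parametrizations.

Let $\cA_n$ be obtained by adding $\cS_n$ to $\cA_{n-1}$ with a small
parameter $\eta_n$. By Lemma~\ref{lem:train}, $\cC_n$ is nonempty. If
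$\eta_n$ is small enough, then every $\omega'\in\cC_n$ has a
\emph{parent} $\omega\in\cC_{n-1}$ with the following properties;
otherwise Proposition~\ref{prop:add} would give a contradiction.
\begin{enumerate}[(P1)]
\item On $[0,t_{n-1}]$, the boundaries of the old components of $\omega'$
are $\alpha_n$-close in $C^n$ to those of $\omega$.
\item On $[0,t_{n-1}]$, the component corresponding to a vortex $Z$ of
$\cS_n$ lies within $\alpha_n$ of $X^\omega(t,Z(0))$, and
\[
 |X^{\omega'}(t,y)-X^\omega(t,X_n(0,y))|\le\alpha_n\qquad(y\in E_n).
\]
\item For $t\ge t_{n-1}$, the point $X^{\omega'}(t,p_n)$ has height at
least $h_n-2$.
\end{enumerate}

For each $\nu$, choose $\omega^\nu_\nu\in\cC_\nu$ and successive parents
$\omega^\nu_n\in\cC_n$, $n<\nu$. Fix $n$. At time $0$, by (P1), the
components of $\omega^\nu_\nu$ from the first $n$ generations are within
$2\alpha_{n+1}$ of those of $\omega^\nu_n$ in $C^{n+1}$. By (P1), (P2)
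and Proposition~\ref{prop:sequence}(i), all later components lie within
$2\alpha_{n+1}$ of $X^{\omega^\nu_n}(0,E_n)$. For $n=0$, this places all
components in a fixed compact subset of $\HH$. Their areas are therefore
summable.

Along a diagonal subsequence $\nu\to\infty$, each initial component
converges in $C^\infty$ to a smooth Jordan domain, at positive distance
from the union of the other limits. Let $D_0$ be the union of these
domains. Then $\omega^\nu_\nu(0)\to\mathbf1_{D_0}$ in $L^1$. By
stability, each component converges at every time to the corresponding
component of $D_t$. These components remain smooth and separated.

Let $t\in[t_{n-1},t_n]$, and let $Z$ be the vortex of $\cS_m$ given by
Proposition~\ref{prop:sequence}(iii). For $\nu\ge m$, apply (P2) at the
steps $n+1,\dots,m$ and (P1) at the later steps. At time $t$, the
component of $\omega^\nu_\nu$ corresponding to $Z$ lies within
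$2\alpha_{n+1}\le1$ of $X^{\omega^\nu_n}(t,p_n)$. By (P3) it has height
at least $h_n-3$. Passing to the limit,
\[
 \sup_{x\in D_t}x_2\ge h_n-3\qquad(t_{n-1}\le t\le t_n).
\]
Since $t_n\to\infty$ and $h_n\to\infty$, the height tends to infinity.
Finally, $\omega(t,\lambda x)$ solves \eqref{eq:euler} whenever $\omega$
does, so a dilation places the closure of $D_0$ in $B_1(0)$.
\end{proof}

\appendix
\section{The shape estimate}\label{app:shape}
\begin{proof}[Proof of Lemma~\ref{lem:shape}]
\noindent\textbf{Step 1: The contour equation.}
Put $X_\varphi=\sqrt{1+2\varphi}\,e^{i\theta}$, and let $\Omega$ be the
domain enclosed by this curve. In the variable $X=(x-z)/\eps$, the stream
function divided by $\eps^2$ equals, up to an affine function,
\[
 \psi(X)=\frac1{2\pi}\int_\Omega\bigl(g_\mu(X,X')-\log|X-X'|\bigr)\,dX'+V(X).
\]
Here $g_\mu=\operatorname{Re}(\log(1+w)-w)$ with
$w=\mu(X-\overline{X'})/(2i)$. This kernel is smooth and symmetric, with
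$g_\mu=O(\mu^2)$ and $\partial_\mu g_\mu=O(\mu)$. Let $\ell$ be the mean
of $\nabla\psi$ over $\Omega$. In the frame of the centroid the stream
function is $\psi-\ell\cdot X$, and
\begin{equation}\label{eq:contour}
 \partial_t\varphi=\partial_\theta\cG=f-\beta\,\partial_\theta\varphi,\qquad
 \cG(\varphi,P)=\psi(X_\varphi)-\ell\cdot X_\varphi .
\end{equation}
In terms of the polar components of the velocity on the boundary,
$f=|X_\varphi|u_r$ and $\beta=u_\theta/|X_\varphi|$. The right side is
tangent to the manifold
\[
 \mathcal M=\Bigl\{\varphi:\ \int\varphi\,d\theta=0,\ \int_\Omega X\,dX=0\Bigr\}.
\]
Near $0$, this manifold is a graph over the range of the projection $\Pi$
onto the Fourier modes $|k|\ge2$.

For $\varphi$ small in $H^3$ and every $s\ge3$, the maps $f$ and $\beta$
are smooth from $H^s$ to $H^s$. They and their derivatives satisfy tame
bounds, that is, bounds linear in the $H^s$ norms. This is clear for the
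contributions of $g_\mu$ and $V$. The logarithm contributes the conjugate
velocity
\[
 \frac1{4\pi}\oint_{\partial\Omega}\frac{\overline X-\overline{X'}}{X-X'}\,dX' .
\]
Write $X_\varphi=\zeta+\chi(\zeta)$, $|\zeta|=1$, and expand the
denominator in the divided difference
$\mathrm d\chi=(\chi(\zeta)-\chi(\zeta'))/(\zeta-\zeta')$. The terms have
the form
$\oint\mathrm d\chi_1\cdots\mathrm d\chi_n\,\chi_0'(\zeta')\,d\zeta'$.
For $\chi_i=\zeta^{k_i}$ with $k_i\ne0$, the factor $\mathrm d\chi_i$ is
a sum of $|k_i|$ monomials with distinct powers of $\zeta'$. The integral
vanishes unless $|k_0|\le\sum_{i\ge1}|k_i|$, and it is a monomial of
degree $\sum k_i-n$ with coefficient at most
$2\pi n\prod|k_i|/\max|k_i|$. Its $H^s$ norm is thus bounded, up to a
power of $n$, by products of one $H^s$ norm and the norms
$\sum_k|k||\widehat\chi_i(k)|\lesssim\|\chi_i\|_{H^2}$ of the other
factors. Summing the series proves the claim.

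\medskip\noindent\textbf{Step 2: Steady shapes.}
At $(\varphi,P)=(0,0)$ we have $f=0$ and $\beta=1/2$. The linearization
of $\Pi\partial_\theta\cG$ there is $-\partial_\theta A_0$, where $A_0$
has the symbol $\frac12(1-|k|^{-1})\ge\frac14$. The implicit function
theorem in $H^3$ gives $\varphi_*(P)\in\mathcal M$ with
$\Pi\partial_\theta\cG=0$. By tangency, $\partial_\theta\cG=0$. The
identity $\partial_\theta\varphi_*=f/\beta$ and its derivative in $P$
give the stated bounds in every $H^s$. For an isolated component, $V=0$
and $z_2$ is constant, so $\varphi_*(\mu,0)$ describes a translating
patch.

\medskip\noindent\textbf{Step 3: The linearized energy.}
Mark quantities at $\varphi_*$ with a star. Then
\[
 D\cG\,h=-Ah-(D\ell\,h)\cdot X_*,\qquad
 Ah=\beta_*h-\int\mathcal K(\theta,\theta')h(\theta')\,d\theta',
\]
where $\mathcal K$ is the kernel of $\psi$ restricted to the curve. It is
symmetric and differs from
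$-\frac1{2\pi}\log|e^{i\theta}-e^{i\theta'}|$ by a smooth kernel of size
$O(|P|)$. In particular, the integral operator gains one derivative. The
tangent space of $\mathcal M$ at $\varphi_*$ is
\[
 \mathcal T=\Bigl\{h:\ \int h\,d\theta=0,\ \int X_*h\,d\theta=0\Bigr\}.
\]
Since $\varphi_*$ is steady, $\partial_\theta D\cG$ maps $\mathcal T$ to
$\mathcal T$. For $h\in\mathcal T$ we therefore have
\[
 \langle Ah,\partial_\theta D\cG\,h\rangle
 =-\langle D\cG\,h,\partial_\theta D\cG\,h\rangle=0 .
\]
Let $\iota$ be the inverse of $\Pi|_{\mathcal T}$. It differs from the
identity by a smoothing operator of finite rank and size $O(|P|)$. Put
$\cL=\Pi\partial_\theta D\cG\,\iota$ and $\widetilde A=\iota^*A\iota$.
Then $\langle\widetilde Aq,\cL q\rangle=0$, and $\widetilde A\ge1/8$ if
$\delta_1$ is small. Moreover, $\cL$ equals $-\Pi\beta_*\partial_\theta$
plus an operator of order zero, and it is invertible from $\Pi H^1$ to
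$\Pi L^2$. By ellipticity,
\[
 \mathcal E_s:=\langle\widetilde A\cL^sq,\cL^sq\rangle^{1/2}\approx_s\|q\|_{H^s}.
\]

\medskip\noindent\textbf{Step 4: The nonlinear estimate.}
Let $q=\Pi(\varphi-\varphi_*(P))$, so that
$\|q\|_{H^s}\approx_s\|\varphi-\varphi_*\|_{H^s}$. While $\|q\|_{H^3}$ is
small, \eqref{eq:contour} and the tame bounds give
\[
 \partial_tq=\cL q-\Pi\bigl((\beta-\beta_*)\partial_\theta q\bigr)
 +\mathcal N-\Pi\partial_t\varphi_*,\qquad
 \|\mathcal N\|_{H^s}\lesssim_s\|q\|_{H^3}\|q\|_{H^s}.
\]
Differentiate $\mathcal E_s^2$. The term $\cL q$ contributes nothing. The
time derivatives of $\widetilde A$, $\cL$ and $\varphi_*$ contribute
$O_s(|\dot P|(\mathcal E_s+\mathcal E_s^2))$. By the product rule and
interpolation,
\[
 \bigl\|\cL^s\Pi\bigl((\beta-\beta_*)\partial_\theta q\bigr)
 -\Pi\bigl((\beta-\beta_*)\partial_\theta\cL^sq\bigr)\bigr\|_{L^2}
 \lesssim_s\|q\|_{H^3}\|q\|_{H^s}.
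\]
The operator $\widetilde A$ is multiplication by $\beta_*$ up to an
operator that gains one derivative. An integration by parts therefore
bounds the remaining transport term by
$C\|\beta-\beta_*\|_{C^1}\mathcal E_s^2$. Hence
\[
 |\dot{\mathcal E}_s|\lesssim_s|\dot P|+\bigl(|\dot P|+\mathcal E_3\bigr)\mathcal E_s .
\]
For $s=3$ and small $\delta_1$, a continuity argument backward from $t_1$
gives $\mathcal E_3\lesssim m_3$, so the boundary remains a graph. Then
$\int(|\dot P|+\mathcal E_3)\,dt\lesssim\delta_1$, and Gr\"onwall's
inequality gives the estimate for every $s$.
\end{proof}

\section{The concentration estimate}\label{app:concentration}
\begin{proof}[Proof of Lemma~\ref{lem:concentration}]
Measure positions from the centroid, and let $I_p$ be the mean of $|x|^p$
over the patch. The external field contributes $O_p(\Lambda I_p)$ to
$\dot I_p$. After symmetrization, the self-induced velocity contributes a
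constant multiple of $\gamma$ times the double mean of
\[
 \frac{(x_1y_2-x_2y_1)\bigl(|x|^{p-2}-|y|^{p-2}\bigr)}{|x-y|^2}.
\]
This vanishes for $p=2$. Since
$|x_1y_2-x_2y_1|\le\min(|x|,|y|)\,|x-y|$, it is
$O(|x||y|^{p-3}+|y||x|^{p-3})$ for $p=4,6$. Thus
\[
 |\dot I_2|\lesssim\Lambda I_2,\qquad
 |\dot I_4|\lesssim\Lambda I_4+\gamma I_1^2,\qquad
 |\dot I_6|\lesssim\Lambda I_6+\gamma I_1I_3 .
\]
Using $I_1^2\le I_2$ and $I_3^2\le I_2I_4$, we obtain successively
$I_2\lesssim\eps^2$, $I_4\lesssim\eps^2$ and $I_6\lesssim\eps^3$.

Let $r(t)$ be the largest distance of the patch from its centroid, and
suppose that $r\le1$. At a point where this distance is attained, the
part of the patch in $B_{r/2}(0)$ induces a radial velocity
$O(\gamma I_1/r^2)$. The rest has area $O(\gamma\eps^3/r^6)$, and a set
of area $a$ induces a velocity $O(\sqrt a)$. In the direction of time
under consideration, $r$ therefore grows at a rate at most
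\[
 C\bigl(\Lambda r+\gamma\eps^{1/2}r^{-3}\bigr).
\]
Gr\"onwall's inequality for $r^4$ gives $r^4\lesssim\eps^{1/2}$. This
also shows that $r\le1$ persists.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AJY} K. Abe, I.-J. Jeong, and Y. Yao, \emph{Stability for multiple Lamb dipoles}, preprint, 2025.
\bibitem{BC} A. L. Bertozzi and P. Constantin, \emph{Global regularity for vortex patches}, Comm. Math. Phys. \textbf{152} (1993), 19--28.
\bibitem{CFW} D. Cao, J. Fan, and G. Wang, \emph{An improved bound on the support diameter of nonnegative planar Euler vorticity}, arXiv:2609.16869.
\bibitem{Chemin} J.-Y. Chemin, \emph{Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{26} (1993), 517--542.
\bibitem{ChenSun} S. Chen and Y. Sun, \emph{Remarks on linear growth of vorticity gradients and support diameters for 2D Euler flow in half-plane}, arXiv:2605.31541.
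\bibitem{ChoiJeong} K. Choi and I.-J. Jeong, \emph{Infinite growth in vorticity gradient of compactly supported planar vorticity near Lamb dipole}, Nonlinear Anal. Real World Appl. \textbf{65} (2022), 103470.
\bibitem{Darwin} C. Darwin, \emph{Note on hydrodynamics}, Proc. Cambridge Philos. Soc. \textbf{49} (1953), 342--354.
\bibitem{DDMP} J. D\'avila, M. del Pino, M. Musso, and S. Parmeshwar, \emph{Global in time vortex configurations for the 2D Euler equations}, arXiv:2310.07238.
\bibitem{FGL} J. Fan, D. Guo, and X. Luo, \emph{Large diameter growth for vortex patches}, arXiv:2611.23059.
\bibitem{HmidiMateu} T. Hmidi and J. Mateu, \emph{Existence of corotating and counter-rotating vortex pairs for active scalar equations}, Comm. Math. Phys. \textbf{350} (2017), 699--747.
\bibitem{Iftimie} D. Iftimie, \emph{\'Evolution de tourbillon \`a support compact}, Journ\'ees \'Equations aux D\'eriv\'ees Partielles, Saint-Jean-de-Monts, 1999.
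\bibitem{ILN} D. Iftimie, M. C. Lopes Filho, and H. J. Nussenzveig Lopes, \emph{Large time behavior for vortex evolution in the half-plane}, Comm. Math. Phys. \textbf{237} (2003), 441--469.
\bibitem{ISG} D. Iftimie, T. C. Sideris, and P. Gamblin, \emph{On the evolution of compactly supported planar vorticity}, Comm. Partial Differential Equations \textbf{24} (1999), 1709--1730.
\bibitem{MB} A. J. Majda and A. L. Bertozzi, \emph{Vorticity and incompressible flow}, Cambridge University Press, 2002.
\bibitem{Marchioro} C. Marchioro, \emph{Bounds on the growth of the support of a vortex patch}, Comm. Math. Phys. \textbf{164} (1994), 507--524.
\bibitem{MP} C. Marchioro and M. Pulvirenti, \emph{Vortices and localization in Euler flows}, Comm. Math. Phys. \textbf{154} (1993), 49--61.
\bibitem{Martel} Y. Martel, \emph{Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg--de Vries equations}, Amer. J. Math. \textbf{127} (2005), 1103--1140.
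\bibitem{Merle} F. Merle, \emph{Construction of solutions with exactly $k$ blow-up points for the Schr\"odinger equation with critical nonlinearity}, Comm. Math. Phys. \textbf{129} (1990), 223--240.
\bibitem{Yudovich} V. I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. \textbf{3} (1963), 1032--1066.
\bibitem{Zbarsky} S. Zbarsky, \emph{From point vortices to vortex patches in self-similar expanding configurations}, Comm. Math. Phys. \textbf{388} (2021), 707--733.
\end{thebibliography}
\end{document}
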